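\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}

\title[Fattening at conical singularities]{Fattening at conical singularities:\\ all dimensions and the sharp rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the level set flow of a hypersurface $M^n\subset\R^{n+1}$ with that of its tangent cone at a singular point. For every $n\ge2$, and with no smoothness assumptions, all but countably many members of a nested family fatten if and only if their tangent cones do. For smooth conical singularities and $2\le n\le6$, the short-time dichotomy has no exceptions when $M$ approaches its cone at the rate $o(|\log r|^{-2})$.

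These results are sharp. The dichotomy can fail at the rate $O(|\log r|^{-2})$, and for $n=7$ it can fail when $M$ equals its cone near the vertex. This extends, and corrects, a theorem of Chodosh, Daniels-Holgate and Schulze.
\end{abstract}

\maketitle

\section{Introduction}

Hypersurfaces $M(t)\subset\R^{n+1}$ move by mean curvature when their normal velocity is the mean curvature vector,
\[
(\partial_tx)^\perp=\mathbf H .
\]
A singular hypersurface $M$ may have several evolutions. They all lie in the level set flow $F_t(M)$, and we say that $M$ \emph{fattens} if some $F_t(M)$ has interior points. It \emph{fattens instantly} if this happens for all small $t>0$.

Suppose that $M$ is smooth except at one point, where it has a smooth tangent cone $\cC$. Such hypersurfaces occur as singular time slices of smooth flows \cite{CS}. The main theorem of Chodosh--Daniels-Holgate--Schulze \cite[Theorem 1.1]{CDHS} states that, for $2\le n\le6$, $M$ fattens instantly exactly when $\cC$ fattens. We show that this dichotomy holds in every dimension and for arbitrary cones, up to countably many exceptions. We also show that exceptions do occur, even for $n=2$, and we find the sharp rate of convergence that excludes them for $n\le6$.

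For a closed set $X$ write $X'=\overline{X^c}$. Let $K\subset\R^{n+1}$ be compact and let $W\neq\emptyset,\R^{n+1}$ be a closed cone with vertex $0$, each equal to the closure of its interior. Put $M=\partial K$ and $\cC=\partial W$. Let $\omega(r)$ be the least number such that
\[
\dist(x,W)\le\omega(r)|x|\ \text{ on }K\cap B_r,\qquad \dist(x,W')\le\omega(r)|x|\ \text{ on }K'\cap B_r .
\]
We say that $M$ is \emph{modeled on} $\cC$ if $\omega(r)\to0$ as $r\to0$. No regularity of $M$ or $\cC$ is required. We say \emph{smoothly modeled} if, in addition, $M\setminus\{0\}$ and $\cC\setminus\{0\}$ are smooth embedded hypersurfaces and $\lambda M\to\cC$ in $C^\infty_{loc}(\R^{n+1}\setminus\{0\})$ as $\lambda\to\infty$. The latter is the setting of \cite{CDHS}.

A family $M_s=\partial K_s$, modeled on $\cC_s=\partial W_s$ and indexed by an interval, is \emph{nested} if
\[
K_s\cap K_\sigma'=W_s\cap W_\sigma'=\{0\}\qquad\text{for }s<\sigma .
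\]
Every smoothly modeled $M$ belongs to such a family: move it by a transverse vector field that is homogeneous of degree one near $0$.

\begin{theorem}[Fattening dichotomy in all dimensions]\label{thm:generic}
Let $n\ge2$ and let $M_s$ be a nested family modeled on cones $\cC_s$. For all but countably many $s$ the following holds. If $\cC_s$ fattens, then $M_s$ fattens instantly. If $\cC_s$ does not fatten, then $M_s$ never fattens.
\end{theorem}

For the first implication, the exceptional set depends only on the cones. For closed cones write $V\prec W$ if $V\setminus\{0\}\subset\inte W$, and set
\[
G(W)=\bigcup_{V\prec W}F_1(V)\subset F_1(W).
\]
Call $\cC$ \emph{non-critical} if $G(W)$ is dense in $F_1(W)$ and $G(W')$ is dense in $F_1(W')$.

\begin{theorem}[Structure theorem in all dimensions]\label{thm:structure}
Let $n\ge2$ and let $M$ be modeled on $\cC$.
\begin{enumerate}
\item[(i)] For small $t>0$, the set $t^{-1/2}F_t(K)$ contains any given compact subset of $G(W)$ and misses any given compact subset of $F_1(W)^c$. The same holds for $K'$ and $W'$.
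\item[(ii)] If $\cC$ is non-critical, then $t^{-1/2}F_t(M)\to F_1(\cC)$ in the local Hausdorff sense as $t\searrow0$. If moreover $\cC$ fattens, there is $c>0$ such that $F_t(M)$ contains a ball of radius $c\sqrt t$ for all small $t>0$.
\item[(iii)] A family of cones with $W_s\prec W_\sigma$ for $s<\sigma$ has at most countably many critical members.
\end{enumerate}
\end{theorem}

At a critical cone the outcome depends on $\omega$. The next theorem covers every smooth cone in low dimensions. Its rate hypothesis involves no derivatives.

\begin{theorem}[Dichotomy without exceptions]\label{thm:rate}
Let $2\le n\le6$, and let $M$ be smoothly modeled on $\cC$ with
\begin{equation}\label{eq:rate}
\omega(r)=o\big(|\log r|^{-2}\big).
\end{equation}
Then $t^{-1/2}F_t(M)\to F_1(\cC)$ in the local Hausdorff sense. The outer and inner flows of $M$ are smooth for small $t>0$, and their dilates by $t^{-1/2}$ converge locally smoothly to $\partial F_1(W)$ and $\partial F_1(W')$. If $\cC$ fattens, then $M$ fattens instantly. Otherwise $F_t(M)$ is a smooth hypersurface for all small $t>0$.
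\end{theorem}

\begin{theorem}[Sharpness]\label{thm:sharp}
In each of the following cases there is a hypersurface $M$, smoothly modeled on a cone $\cC$, such that $\cC$ fattens but $M$ never fattens.
\begin{enumerate}
\item[(a)] Any $n\ge2$, with $\cC$ a round double cone and $\omega(r)=O(|\log r|^{-2})$.
\item[(b)] $n=7$, with $M\cap B_1=\cC\cap B_1$.
\end{enumerate}
\end{theorem}

So the exceptional set in Theorem \ref{thm:generic} can be nonempty in every dimension. In Theorem \ref{thm:rate} one cannot replace $o$ by $O$, and no rate suffices for $n=7$.

\subsection{Related work}

The closest work is \cite{CDHS}, which we cite with its arXiv numbering. No rate is assumed there. The example in Theorem \ref{thm:sharp}(a) therefore contradicts \cite[Theorem 1.1]{CDHS} as stated, as well as the convergence assertions in Theorems 1.2 and 1.3 of that paper.

The difficulty lies in \cite[Lemma 2.5]{CDHS}, which asserts that every outermost expander carries a positive Jacobi field of linear growth. It is deduced from a lemma of Deruelle--Schulze \cite{DS} that assumes a differentiable family of expanders. Differentiable dependence on the cone fails at a fold, where a stable and an unstable expander merge. For cones where the Jacobi field exists, our examples raise no objection to the argument of \cite{CDHS}. Nor do they contradict its smoothness and uniqueness statements. We do not know whether the last assertion of Theorem \ref{thm:rate} holds without a rate.

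Under a power rate of convergence with all derivatives, J.~Chen \cite{Ch} recently constructed, in every dimension, a flow out of $M$ modeled on any prescribed smooth connected expander asymptotic to $\cC$. This gives non-uniqueness when there are two such expanders; see \cite{HMW} for cones with many. That existence theorem does not identify the level set flow or give uniqueness, and it does not apply to singular cones or singular expanders.

Outermost expanders were studied in \cite{I2,CCMS}. The critical angle for double cones is due to Angenent--Ilmanen--Chopp \cite{AIC} and Helmensdorfer \cite{He}. It is classical that at most countably many of a family of \emph{disjoint} compact hypersurfaces fatten \cite{ES,I1}. The members of our families all pass through $0$, and uncountably many of them may fatten.

\subsection{Strategy of proof}

For $n\ge7$ the outermost expanders can be singular, so we do not linearize about them. We prove instead that two weak flows which meet only at $0$, with an angle between them there, move a distance $c\sqrt t$ apart. The proof is a two-point maximum principle for $|x-y|^2-2a\,x\cdot y$. The estimate is related to Ilmanen's localized avoidance principle \cite[Appendix C]{CCMS} and his strong maximum principle \cite{I3}. It yields Theorems \ref{thm:generic} and \ref{thm:structure}.

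For Theorem \ref{thm:rate} we keep the idea from \cite{CDHS} of placing barriers first over the outermost expander and then over the flow itself. Our barriers must move in the rescaled picture. The model near a fold is the equation $a'(\tau)=-a^2-\omega(e^{\tau/2})$ with $\tau=\log t$, whose classical (Kneser) threshold for solvability near $\tau=-\infty$ is $\omega\sim\tau^{-2}$. This suggests barriers of height $1/|\tau|$, which turn out to need only weak stability.

Theorem \ref{thm:sharp}(a) uses the test function method from blow-up theory \cite{MP}. Theorem \ref{thm:sharp}(b) uses the cone over $S^1\times S^5$, which minimizes area on one side only \cite{Si,Lin}.

\subsection{Organization}

Section \ref{sec:prelim} contains preliminaries, and Section \ref{sec:avoid} proves the avoidance estimate. Theorems \ref{thm:generic} and \ref{thm:structure} are proved in Section \ref{sec:fat}, Theorem \ref{thm:rate} in Sections \ref{sec:barriers} and \ref{sec:unique}, and Theorem \ref{thm:sharp} in Section \ref{sec:examples}. Appendix \ref{app} constructs the expander used in the first example.

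\section{Preliminaries}\label{sec:prelim}

We write $\jb y=(1+|y|^2)^{1/2}$, and $\tr_P$ for the trace over a hyperplane $P$. The notation $f\asymp g$ means $cg\le f\le Cg$.

\subsection{Weak set flows}

A \emph{weak set flow} is a closed set $Z\subset\R^{n+1}\times[0,\infty)$ whose indicator function is a viscosity subsolution, for $t>0$, of
\[
u_t=\tr_{Du^\perp}D^2u .
\]
Examples are supports of integral Brakke flows and closed regions bounded by smooth flows. The level set flow $F(X)$, with slices $F_t(X)$, is the largest weak set flow starting inside the closed set $X$. We use the following standard facts \cite{CGG,ES,Gi,I1,HW2}.

\begin{enumerate}
\item[(W1)] $F_t$ is a semigroup. It preserves inclusions and commutes with parabolic scaling.
\item[(W2)] For $s<t$, each point of $Z(t)$ is within $\sqrt{2n(t-s)}$ of $Z(s)$. The distance between two weak set flows, one of which starts from a compact set, is nondecreasing.
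\item[(W3)] The set of subsequential limit points of a sequence of weak set flows $Z_j$ is a weak set flow. Its initial slice consists of the subsequential limit points of $Z_j(0)$.
\item[(W4)] With $X^\delta=\{\dist(\cdot,X)\ge\delta\}$,
\[
F_t(\partial X)=F_t(X)\cap F_t(X'),\qquad F_t(X)^c=\bigcup_{\delta>0}F_t(X^\delta)\subset F_t(X').
\]
\end{enumerate}
Property (W4) is read off from the solution whose initial value is the signed distance to $\partial X$.

We say that $Z$ \emph{touches} a function $\varphi$ at $(x_0,t_0)\in Z$, with $t_0>0$, if $\varphi(x_0,t_0)=0$ and $\varphi\le0$ at all nearby points of $Z$ with $t\le t_0$. If $\varphi$ is smooth there and $D\varphi\ne0$, then
\begin{equation}\label{eq:touch}
\varphi_t\ge\tr_{D\varphi^\perp}D^2\varphi .
\end{equation}
Suppose a continuous $\varphi$ is negative on $Z$ along the parabolic boundary of a compact region, but not throughout the region. Then (W2) shows that $Z$ touches $\varphi$ at the first time negativity fails.

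\begin{lemma}\label{lem:two}
Let $Y,Z$ be weak set flows and let $\Psi(x,y,t)$ be smooth. Suppose that the restriction of $\Psi$ to $\{x\in Y(t),\,y\in Z(t),\,t\le t_0\}$ has a local minimum at $(x_0,y_0,t_0)$, where $t_0>0$ and $D_x\Psi,D_y\Psi\ne0$. Then, for any orthonormal bases $e_i$ of $D_x\Psi^\perp$ and $f_i$ of $D_y\Psi^\perp$,
\[
\Psi_t\le\sum_{i=1}^nD^2\Psi\big((e_i,f_i),(e_i,f_i)\big).
\]
\end{lemma}

\begin{proof}
Add $|x-x_0|^4+|y-y_0|^4+(t-t_0)^2+\eps/(t_0-t)$ to $\Psi$. By (W2), the new function has local minima with $t<t_0$ that converge to $(x_0,y_0,t_0)$ as $\eps\to0$. The last added term has positive time derivative. It therefore suffices to treat a minimum that is two-sided in time.

Then $1_Y(x,t)+1_Z(y,t)-\Psi$ has a local maximum. For each $\eps>0$, the parabolic theorem on sums \cite[Theorem 8.3]{CIL} gives limiting superjets $(b_1,D_x\Psi,X_1)$ of $1_Y$ and $(b_2,D_y\Psi,X_2)$ of $1_Z$ with
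\[
b_1+b_2=\Psi_t,\qquad \operatorname{diag}(X_1,X_2)\le D^2\Psi+\eps(D^2\Psi)^2 .
\]
The subsolution property gives $b_1\le\sum X_1(e_i,e_i)$ and $b_2\le\sum X_2(f_i,f_i)$. Add these and let $\eps\to0$.
\end{proof}

\subsection{Touching near a smooth flow}

\begin{lemma}\label{lem:lin}
Let $d$ be the signed distance, with either orientation, to a smooth mean curvature flow $N(t)$. Suppose a weak set flow touches $d-v$ at a point near which $d$ and $v$ are smooth. Let $P$ and $A$ be the tangent plane and second fundamental form at the nearest point of $N(t)$. If $|A||v|\le\frac12$ and $|Dv|\le\frac12$, then
\[
v_t-\tr_PD^2v-|A|^2v\le C(n)\big(|A|^3v^2+|A||Dv|^2+|Dv||D^2v|\big).
\]
\end{lemma}

\begin{proof}
In terms of the principal curvatures,
\[
d_t-\Delta d=\sum_i\frac{k_i^2d}{1-k_id}=|A|^2d+O(|A|^3d^2).
\]
The unit vector $e$ along $Dd-Dv$ satisfies $|e-Dd|\le2|Dv|$. Since $D^2d(Dd,\cdot)=0$, we have $|D^2d(e,e)|\le C|A||Dv|^2$. Also $|\tr_{e^\perp}D^2v-\tr_PD^2v|\le C|Dv||D^2v|$. Now apply \eqref{eq:touch}, using $d=v$ at the point.
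\end{proof}

In Sections \ref{sec:barriers} and \ref{sec:unique} we use the variables
\[
y=x/\sqrt t,\qquad \ell=\log(1/t).
\]
For $v=\sqrt t\,w(y,\ell)$, and with $A$ now belonging to $t^{-1/2}N(t)$, the conclusion reads
\begin{equation}\label{eq:lin}
-w_\ell-\cL w\le C\big(|A|^3w^2+|A||Dw|^2+|Dw||D^2w|\big),
\end{equation}
where
\[
\cL w=\tr_PD^2w+\tfrac12y\cdot Dw+(|A|^2-\tfrac12)w .
\]
On an expander $\Sigma$, that is, a hypersurface with $\mathbf H=y^\perp/2$, this is the Jacobi operator $L_\Sigma=\Delta_\Sigma+\frac12y\cdot\nabla_\Sigma+|A|^2-\frac12$ applied to $w|_\Sigma$.

\subsection{Outermost flows and expanders}\label{sec:outer}

This subsection is used only for Theorem \ref{thm:rate}. Let $2\le n\le6$ and let $M$ be smoothly modeled on $\cC$. We need two known results.

First, the \emph{outer flow} $N$ of $M$ is the spacetime boundary of $F(K)$. It is the support of a unit-regular integral Brakke flow starting from $\mathcal H^n\lfloor M$; see \cite{HW1} and \cite[Proposition 2.2]{CDHS}. The inner flow is obtained in the same way from $K'$.

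Second, $F_1(W)$ is a smooth closed domain whose boundary $\Sigma$ is a stable expander, smoothly asymptotic to $\cC$. The same holds for $W'$. If $\cC$ does not fatten, the two domains are the two sides of $\Sigma=F_1(\cC)$. See \cite{I2} and \cite[Theorem 8.21]{CCMS}, as summarized in \cite[Theorem 2.4]{CDHS}. Recall also that expanders have no compact components.

For small $s\ge0$, let $W_s$ be the cone over the closed $s$-neighborhood of the link of $W$. Put $\Sigma_s=\partial F_1(W_s)$, and let $d_s$ be the signed distance to $\Sigma_s$, negative inside $F_1(W_s)$.

\begin{lemma}\label{lem:family}
As $s\to0$, $\Sigma_s\to\Sigma$ locally smoothly. Uniformly for small $s$, we have $|\nabla^kA_{\Sigma_s}|\le C_k\jb y^{-1-k}$, and $d_s$ is smooth where $|d_s|\le c\jb y$.
\end{lemma}

\begin{proof}
Apply pseudolocality \cite[Theorem 1.5]{INS} and interior estimates to the flows $\sqrt t\,\Sigma_s$. Outside a fixed ball, they show that $\Sigma_s$ is a small graph over $\partial W_s$ with the stated bounds. By monotonicity, the $\Sigma_s$ have uniform local area bounds. They are stable minimal hypersurfaces for a conformal metric, so subsequences converge smoothly by \cite{SS}. The multiplicity is one on the ends, hence everywhere. The limit is $\Sigma$, because $F_1(W_s)$ decreases to $F_1(W)$ by (W3).
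\end{proof}

\section{Angular avoidance}\label{sec:avoid}

\begin{prop}\label{prop:avoid}
Let $n\ge2$ and $c\in(0,1)$. There is $c'>0$ with the following property. Let $V,X$ be closed sets such that $V\cap B_r\subset X$ and
\[
\dist(x,X^c)\ge c|x|\qquad\text{for }x\in V\cap B_r .
\]
Then $\dist(x,F_t(X)^c)\ge c'\sqrt t$ for all $x\in F_t(V)\cap B_{r/2}$ and $0<t\le c'r^2$.
\end{prop}

\begin{proof}
Scale so that $r=4$, and put
\[
Q(x,y)=|x-y|^2-2a\,x\cdot y .
\]
Since $x\cdot y\le|x|^2+|x||x-y|$, we can fix $a=a(c)\in(0,1)$ so that
\begin{equation}\label{eq:Q}
Q\ge\tfrac12|x-y|^2\qquad\text{whenever }|x-y|\ge\tfrac c4|x| .
\end{equation}
Choose $T>0$ with $\sqrt{2nT}\le c/4$ and $2aT<c^2/8$. Fix $\delta>0$. We claim that
\[
\Psi:=Q-2at>0\qquad\text{for }x\in F_t(V)\cap\overline{B_2},\quad y\in F_t(X^\delta),\quad t\le T .
\]
At $t=0$ we have $|x-y|\ge\max\{c|x|,\delta\}$, so \eqref{eq:Q} gives the claim. If $|x|=2$, then by (W2) the point $x$ is within $c/4$ of $V\cap(B_3\setminus B_1)$, and $y$ is within $c/4$ of $X^c$. So $|x-y|\ge c/2$, and $Q\ge c^2/8>2at$.

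If the claim fails, then at the first time of failure there is a point with $t>0$, $|x|<2$ and $\Psi=0$. It is a local minimum in the sense of Lemma \ref{lem:two}, and $Q=2at>0$ there. Write
\[
b=1+a,\qquad p=\tfrac12D_xQ=x-by,\qquad q=-\tfrac12D_yQ=bx-y .
\]
Expanding gives
\[
|p|^2=Q+(b^2-1)|y|^2,\qquad |q|^2=Q+(b^2-1)|x|^2,
\]
\[
2b\,p\cdot q=|p|^2+|q|^2+(b^2-1)Q .
\]
Hence $p,q\ne0$, and the angle $\gamma$ between them satisfies $b\cos\gamma\ge1$. Choose orthonormal bases of $p^\perp$ and $q^\perp$ with $e_i=f_i$ for $i<n$ and $e_n\cdot f_n=\cos\gamma$. Lemma \ref{lem:two} yields
\[
-2a\le\sum_i(4-4b\,e_i\cdot f_i)=4n-4b(n-1)-4b\cos\gamma\le-4(n-1)a .
\]
This is impossible for $n\ge2$, which proves the claim.

As $\delta$ was arbitrary, (W4) gives $Q>2at$ for every $y\notin F_t(X)$. Finally $-x\cdot y\le\frac14|x-y|^2$, so $Q\le2|x-y|^2$ and $|x-y|^2\ge at$.
\end{proof}

\begin{corollary}\label{cor:strict}
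If $V\prec W$, then $F_1(V)\subset\inte F_1(W)$. The set $G(W)$ is open, and each of its compact subsets lies in $F_1(V)$ for a single $V\prec W$.
\end{corollary}

\begin{proof}
For the first assertion, apply Proposition \ref{prop:avoid} with $X=W$ and $r$ large. For the others, let $V_\eps=\{x:\dist(x,W')\ge\eps|x|\}$. Then $V_\eps\prec V_{\eps/2}\prec W$, and every $V\prec W$ lies in some $V_\eps$. Thus $G(W)$ is the increasing union of the open sets $\inte F_1(V_\eps)$.
\end{proof}

\section{Fattening}\label{sec:fat}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
(i) Let $E\subset G(W)$ be compact, and choose $V\prec W$ with $E\subset F_1(V)$. Since $\omega\to0$, there are $c,r>0$ such that $V\cap B_r\subset K$ and $\dist(x,K^c)\ge c|x|$ on $V\cap B_r$. For small $t$, Proposition \ref{prop:avoid} gives
\[
\sqrt t\,E\subset F_t(V)\cap B_{r/2}\subset F_t(K).
\]
If $t_j\to0$, all limit points of $t_j^{-1/2}K$ lie in $W$. By (W3), all limit points of $t_j^{-1/2}F_{t_j}(K)=F_1(t_j^{-1/2}K)$ lie in $F_1(W)$. Both arguments apply to $K'$ and $W'$.

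(ii) By (i) and (W4), the limit points of $t^{-1/2}F_t(M)$ lie in $F_1(\cC)$. Conversely, let $B$ be an open ball meeting $F_1(\cC)$. It meets both $G(W)$ and $G(W')$, so for small $t$ it meets both $t^{-1/2}F_t(K)$ and $t^{-1/2}F_t(K')$. These two closed sets cover the connected set $B$. They therefore intersect in $B$, and the convergence follows.

If $B\subset F_1(\cC)$, then $G(W)\cap B$ and $G(W')\cap B$ are open and dense in $B$. Their intersection contains a closed ball, which by (i) lies in $t^{-1/2}F_t(M)$ for all small $t$.

(iii) If $G(W_s)$ is not dense in $F_1(W_s)$, choose a ball with rational center and radius that meets $F_1(W_s)$ and misses $G(W_s)$. This ball meets $F_1(W_\sigma)$ exactly when $\sigma\ge s$, so it determines $s$. There are thus only countably many such $s$. The same argument applies to $W_s'$ with the order reversed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
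Let $S$ be the set of $s$ for which $\cC_s$ is non-critical and does not fatten. By Theorem \ref{thm:structure}, it remains to show that $M_s$ fattens for at most countably many $s\in S$.

Let $s\in S$ and $\sigma>s$. Then
\begin{equation}\label{eq:disj}
F_1(W_s)\cap F_1(W_\sigma')=\emptyset .
\end{equation}
Indeed, $W_\sigma'\prec W_s'$, so by Corollary \ref{cor:strict} a common point would be the center of a ball in $F_1(W_s')$. That ball would meet the open set $G(W_s)$, and $F_1(\cC_s)$ would have interior.

Next, $F_t(K_s)$ and $F_t(K_\sigma')$ are disjoint for all small $t>0$. Suppose instead that they share points $x_j$ at times $t_j\searrow0$. Each $x_j$ is within $\sqrt{2nt_j}$ of both $K_s$ and $K_\sigma'$, so $x_j\to0$. If $|x_j|/\sqrt{t_j}$ is unbounded, a subsequence of $x_j/|x_j|$ converges to a unit vector in $W_s\cap W_\sigma'$, which is impossible. Otherwise a subsequence of $x_j/\sqrt{t_j}$ converges, and Theorem \ref{thm:structure}(i) contradicts \eqref{eq:disj}.

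By (W2), the two flows are disjoint for every $t>0$. Hence the spacetime sets $F(M_s)\cap\{t>0\}$, $s\in S$, are pairwise disjoint. If $M_s$ fattens, its set contains a shrinking ball and so has interior points. This can happen for only countably many $s\in S$.
\end{proof}

\section{Expander barriers}\label{sec:barriers}

In this section and the next we assume the hypotheses of Theorem \ref{thm:rate} and use the notation of Section \ref{sec:outer}. In place of a growing Jacobi field we use a decaying supersolution, which stability always provides.

\begin{lemma}\label{lem:Phi}
For small $s\ge0$ there is a smooth function $\Phi_s:\R^{n+1}\to[0,1]$ with
\[
L_{\Sigma_s}\Phi_s\le0,\qquad |D^j\Phi_s|\le C\jb y^{-3}\quad(0\le j\le3),
\]
and $\Phi_s\ge c(R)>0$ on $\Sigma_s\cap B_R$ for each $R$. The constants do not depend on $s$.
\end{lemma}

\begin{proof}
Write $L=L_{\Sigma_s}$. We have $L\jb y^{-6}=(-\frac72+O(\jb y^{-2}))\jb y^{-6}$. Fix $R_0$ so that, outside $B_{R_0}$, this is negative, $|A|^2\le\frac14$, and $\Sigma_s$ consists of graphical ends. Let $\chi\ge0$ be a smooth cutoff equal to $1$ on $B_{R_0}$ and supported in $B_{2R_0}$.

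Let $\Gamma$ be a component of $\Sigma_s$ and let $R\ge3R_0$. Since $\Gamma$ is stable and noncompact, $\Gamma\cap B_R$ is strictly stable. Minimizing the second variation subject to $\int\chi\phi^2e^{|y|^2/4}=1$ gives a positive solution of
\[
L\phi_R=-\mu_R\chi\phi_R\quad\text{on }\Gamma\cap B_R
\]
with zero boundary values. Here $\mu_R>0$ is nonincreasing in $R$ and bounded uniformly in $s$. Renormalize so that $\max\phi_R=1$. By the maximum principle, the maximum is attained in $\overline{B_{2R_0}}$, and $\phi_R\le C\jb y^{-6}$.

A subsequence converges as $R\to\infty$ to a function $\phi$ with $L\phi\le0$. The Harnack inequality and Lemma \ref{lem:family} give the uniform local lower bounds. Interior estimates on balls of radius $c/\jb y$ give $|\nabla^j\phi|\le C\jb y^{j-6}$. Extend $\phi$ constantly along normals, and cut it off inside a tubular neighborhood of fixed width.
\end{proof}

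\begin{prop}\label{prop:trap}
Uniformly for $|y|\le\ell$, as $t\to0$,
\[
d_0\le o(1/\ell)\ \text{ on }t^{-1/2}F_t(K),\qquad -d_0\le o(1/\ell)\ \text{ on }t^{-1/2}F_t(K)^c .
\]
The corresponding statement holds for $K'$ and $W'$.
\end{prop}

\begin{proof}
Put $g=1+\jb y$ and
\[
w=\eta\Big(\frac{\Phi_s}{\ell}+\frac{\kappa g}{\ell^2}\Big).
\]
We choose $\kappa$ small, then take any sufficiently small $\eta>0$, and then $\ell_0$ large. None of these choices depends on $s$.

\emph{Step 1: no weak set flow touches $\pm d_s-w$ when $\ell\ge\ell_0$.} Let $y$ be a touching point and $p$ its nearest point on $\Sigma_s$. Then $|y-p|=w\le C\eta\jb y/\ell$. By Lemma \ref{lem:family}, we may apply \eqref{eq:lin} with $N(t)=\sqrt t\,\Sigma_s$. Since $|A|\le C/\jb y$, its right side is at most $C\eta^2/\ell^2$.

With $P$ and $A$ frozen at $p$, the function $\cL\Phi_s$ has gradient $O(\jb y^{-2})$ and is nonpositive at $p$. Hence $\cL\Phi_s(y)\le C\eta/\ell$. Also $g-y\cdot Dg\ge1$, so $-\cL g\ge\frac12-C_1/\jb y$. Therefore
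\[
-w_\ell-\cL w\ge\frac{\eta}{\ell^2}\Big[\Phi_s(y)+\kappa\Big(\frac12-\frac{C_1}{\jb y}\Big)-C\eta\Big].
\]
If $\jb y\le4C_1$ and $\ell$ is large, then $\Phi_s(y)$ has a fixed positive lower bound. So for small $\kappa$ the first two terms in the bracket sum to at least $\kappa/4$, wherever $y$ lies. For small $\eta$ this contradicts \eqref{eq:lin}.

\emph{Step 2: the lateral boundary.} We compare in the region $\Omega=\{|x|\le t^{1/4},\ \ell\ge\ell_0\}$. On its lateral boundary $|y|=e^{\ell/4}$, and \eqref{eq:rate} gives $\omega(2|x|)=o(\ell^{-2})$.

By (W2) and (W4), points farther than $\sqrt{2n}$ from $\cC$ lie in $F_1(W)$ if and only if they lie in $W$. As $\cC$ is smooth, $W$ is thus within bounded distance of $F_1(W)\subset F_1(W_s)$, and $W'$ is within bounded distance of $F_1(W)^c$. For $x\in F_t(K)$ on the lateral boundary, (W2) now gives
\[
d_s(y)\le C+2|y|\,\omega(2|x|)=o(|y|/\ell^2)<w,
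\]
provided $\ell_0$ is large. Likewise $-d_0(y)<w$ for $x\in F_t(K')$ on the lateral boundary.

\emph{Step 3: comparison.} Fix $s>0$. Proposition \ref{prop:avoid}, with $V=K$ and $X=W_s$, shows that $d_s\le0<w$ on $F(K)\cap\Omega$ at all sufficiently small times. By Steps 1 and 2, $d_s<w$ on all of $F(K)\cap\Omega$.

Now take $s=0$ and $\delta>0$. The flow $F(K^\delta)$ misses $\Omega$ at all sufficiently small times. By Steps 1 and 2, $-d_0<w$ on $F(K^\delta)\cap\Omega$. By (W4), this holds on $\Omega\setminus F(K)$.

For $|y|\le\ell$ we have $w\le3\eta/\ell$. Let $s\to0$ in the first estimate, and recall that $\eta$ is arbitrarily small. Compactness of $K$ was not used, so the proof applies to $K'$.
\end{proof}

In particular, $t^{-1/2}F_t(K)$ eventually contains each compact subset of $\inte F_1(W)$, and similarly for $K'$. These interiors are dense in $F_1(W)$ and $F_1(W')$. The proof of Theorem \ref{thm:structure}(ii) then gives the Hausdorff convergence and the fattening assertion of Theorem \ref{thm:rate}.

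The passage to smooth convergence follows the end of \cite[Section 4]{CDHS}; that part of their argument uses no Jacobi field.

\begin{corollary}\label{cor:smooth}
The outer flow $N(t)$ is smooth for small $t>0$, and $t^{-1/2}N(t)\to\Sigma$ locally smoothly. If $t_j\to0$, $x_j\in F_{t_j}(M)$ and $|x_j|/\sqrt{t_j}\to\infty$, then a subsequence of the flows $t_j^{-1/2}(N(t_jt)-x_j)$ converges smoothly to a static hyperplane through $0$. Both convergences have multiplicity one. The analogous statements hold for the inner flow.
\end{corollary}

\begin{proof}
In the second situation, a subsequence of $t_j^{-1/2}(M-x_j)$ converges smoothly to a hyperplane. The hyperplane contains $0$ by (W3). Pseudolocality and local regularity \cite{INS,Wh} give smooth convergence of the flows.

Now consider a limit of parabolic dilations of the outer Brakke flow about $(0,0)$. By Proposition \ref{prop:trap} it is supported in $\sqrt t\,\Sigma$. By the previous paragraph it has multiplicity one where $|x|/\sqrt t$ is large. Every component of $\Sigma$ is noncompact, so the constancy theorem gives multiplicity one everywhere. Local regularity makes the convergence smooth. The two cases together exclude singular points at times tending to $0$.
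\end{proof}

\section{Uniqueness}\label{sec:unique}

Assume now that $\cC$ does not fatten. We finish the proof of Theorem \ref{thm:rate} by showing that $F_t(M)=N(t)$ for small $t$.

Write $\Phi=\Phi_0$ and $\hat d(y,\ell)=\dist(y,t^{-1/2}N(t))$. In the operator $\cL$, take $P$ and $A$ at the nearest point of $t^{-1/2}N(t)$. By Corollary \ref{cor:smooth}, these hypersurfaces have uniformly bounded curvature and curvature derivatives, and tubular neighborhoods of fixed width. There is also $R$ such that, for small $t$, we have $|A|^2\le\frac14$ whenever $y\in t^{-1/2}F_t(M)$ and $|y|\ge R$.

\begin{lemma}\label{lem:close}
There is $\kappa\in(0,1)$ such that, uniformly for $y\in t^{-1/2}F_t(M)$ as $t\to0$,
\begin{enumerate}
\item[(a)] $\hat d=o(1)$, and $\hat d=o(1/\ell)$ where $|y|\le\ell/2$;
\item[(b)] $\cL\Phi\le o(1/\ell)$;
\item[(c)] $\frac12\Phi+\kappa(\frac12-|A|^2)\ge\kappa/4$.
\end{enumerate}
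\end{lemma}

\begin{proof}
Corollary \ref{cor:smooth} and the convergence $t^{-1/2}F_t(M)\to\Sigma$ give $\hat d=o(1)$. By Proposition \ref{prop:trap}, applied to both $K$ and $K'$, the set $t^{-1/2}F_t(M)\cap B_\ell$ is within $o(1/\ell)$ of $\Sigma$. Recall that $N(t)\subset F_t(M)$.

Let $|y|\le\ell/2$, and rescale so that the current time is $1$. In a backward parabolic neighborhood of $(y,1)$ of fixed small size, both $N$ and the expanding flow of $\Sigma$ are graphs over $P$ with bounded derivatives. The difference of the graph functions is $o(1/\ell)$. It solves a linear, uniformly parabolic equation with uniformly smooth coefficients, so it is $o(1/\ell)$ in $C^2$ on a smaller neighborhood.

This proves (a). It also gives a point $p\in\Sigma$ whose position, tangent plane and squared curvature differ from $y$, $P$ and $|A|^2$ by $o(1/\ell)$. Hence $\cL\Phi(y)\le L_\Sigma\Phi(p)+o(1/\ell)\le o(1/\ell)$. For $|y|\ge\ell/2$, Lemma \ref{lem:Phi} gives $|\cL\Phi|\le C\ell^{-2}$. This proves (b).

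Part (c) is clear for $|y|\ge R$. For $|y|\le R$, the function $\Phi$ has a positive lower bound and $|A|$ is bounded, so (c) holds for small $\kappa$.
\end{proof}

\begin{lemma}\label{lem:notouch}
There are $\eta>0$ and $\ell_0$ with the following property. Let $\beta\in\{\frac12,1\}$, $\sigma>0$, $0\le\delta\le\eta$, and
\[
w=\sigma\ell^{-\beta}(\Phi+\kappa/\ell)+\delta .
\]
Then $F(M)$ does not touch $\hat d-w$ at any point where $\ell\ge\ell_0$, $\sigma\ell^{-\beta}\le\eta/\ell$, and either $\delta=0$ or $|y|\ge R$.
\end{lemma}

\begin{proof}
At a touching point $\hat d=w>0$, so $\hat d$ is locally a smooth signed distance. Put $\alpha=\sigma\ell^{-\beta}$. For large $\ell$, Lemma \ref{lem:close} gives
\[
-w_\ell-\cL w\ge\frac\alpha\ell\Big[\beta\Phi+\kappa\big(\tfrac12-|A|^2\big)-o(1)\Big]+\frac\delta4\ge\frac{\kappa\alpha}{8\ell}+\frac\delta4 .
\]
The right side of \eqref{eq:lin} is at most $C(\alpha^2+\delta^2)\le C\eta(\alpha/\ell+\delta)$. This is a contradiction when $\eta$ is small.
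\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:rate}]
By Lemma \ref{lem:close}(a), we can increase $\ell_0$ so that $\hat d<\eta\Phi/(2\ell)$ on $F(M)$ when $|y|\le R$ and $\ell\ge\ell_0$.

First take $\beta=1$, $\sigma=\eta/2$ and $0<\delta\le\eta$. Then $\hat d<w$ on $F(M)$ at all sufficiently small times, and also wherever $|y|\le R$. By Lemma \ref{lem:notouch}, the inequality holds for all $\ell\ge\ell_0$. Letting $\delta\to0$ gives
\begin{equation}\label{eq:fast}
\hat d\le\frac{\eta}{2\ell}\Big(\Phi+\frac\kappa\ell\Big)\qquad\text{on }F(M)\cap\{\ell\ge\ell_0\}.
\end{equation}

Next fix $\ell_1>\ell_0$, and take $\beta=\frac12$, $\sigma=\eta\ell_1^{-1/2}$ and $\delta=0$. By \eqref{eq:fast}, $\hat d<w$ on $F(M)$ at $\ell=\ell_1$. At the later times $\ell_0\le\ell\le\ell_1$ we have $\sigma\ell^{-1/2}\le\eta/\ell$. So Lemma \ref{lem:notouch} gives
\[
\hat d\le2\eta(\ell\ell_1)^{-1/2}\qquad\text{on }F(M)\cap\{\ell_0\le\ell\le\ell_1\}.
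\]
Let $\ell_1\to\infty$. Then $\hat d=0$, so $F_t(M)=N(t)$ for $0<t\le e^{-\ell_0}$.
\end{proof}

\section{Critical cones}\label{sec:examples}

\subsection{The double cone}

We prove Theorem \ref{thm:sharp}(a). Write points as $(x,z)\in\R^n\times\R$. The tube $\{|x|=u(z,t)\}$ moves by mean curvature when
\begin{equation}\label{eq:rot}
u_t=(\arctan u_z)_z-\frac{n-1}{u}.
\end{equation}
Take $m,U,\zeta$ from Lemma \ref{lem:ode}, and set
\[
\bar u=\sqrt t\,U(z/\sqrt t),\qquad \psi=t^{-1}\zeta(z/\sqrt t),\qquad \bar q=1+\bar u_z^2,\qquad \rho=\sqrt{z^2+2t}.
\]
Then $\bar u$ solves \eqref{eq:rot} with initial value $m|z|$, and $\psi$ solves the adjoint linearized equation
\[
\mathcal P\psi:=\psi_t+(\psi_z/\bar q)_z+(n-1)\psi/\bar u^2=0 .
\]
For $z\ge0$ the lemma gives
\begin{equation}\label{eq:sizes}
\bar u\asymp\rho,\qquad \psi\asymp\rho^{-2},\qquad -\psi_z/\psi\asymp z\rho^{-2},\qquad |\bar q_z|\le C/\rho .
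\end{equation}

Let $W=\{|x|\le m|z|\}$. The weak set flow $\{|x|\le\bar u\}$ starts from $W$, so $0\in\inte F_1(W)$. The static plane $\{z=0\}$ satisfies $\{z=0\}\prec W'$, so $0\in\inte F_1(W')$ by Corollary \ref{cor:strict}. Thus $\cC=\partial W$ fattens.

Let $\Lambda$ be a large constant, fixed below. The function
\[
u_0(z)=z\Big(m-\frac{\Lambda}{\log^2z}\Big)
\]
is increasing and concave on some interval $[0,z_0]$. Extend it to a concave function on $[0,z_1]$, with $z_1<1$, so that $K^+=\{0\le z\le z_1,\ |x|\le u_0(z)\}$ is a convex body that is smooth away from $0$. Let $K^-$ be its mirror image and $K=K^+\cup K^-$. Then $M=\partial K$ is smoothly modeled on $\cC$, with $\omega(r)=O(|\log r|^{-2})$.

Let $\tilde u_0$ be the even $2$-periodic function that equals $\max_{[0,\min\{z,z_1\}]}u_0$ for $z\in[0,1]$. For $\delta>0$, solve \eqref{eq:rot} from the initial time $t=\delta^2$. Use smooth, even, $2$-periodic data that are nondecreasing on $[0,1]$ and satisfy
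\[
\tilde u_0<u(\cdot,\delta^2)\le\tilde u_0+\delta .
\]
The symmetries and the monotonicity are preserved. The solution stays smooth while it is bounded away from zero. So if its maximal time $T_\delta$ is finite, then $\inf_tu(0,t)=0$.

\begin{prop}\label{prop:pinch}
If $\Lambda$ is large, depending only on $n$, then $T_\delta\to0$ as $\delta\to0$.
\end{prop}

\begin{proof}
All constants below depend only on $n$. Positive multiples of $\rho$ are supersolutions of \eqref{eq:rot}, and $u\le m|z|+\delta$ initially. Hence $u\le C\rho$.

For small $\lambda>0$ define
\[
\theta=\rho^\lambda(1-2\rho^\lambda)_+^4,\qquad \xi=\theta\psi .
\]
These vanish for $\rho\ge2^{-1/\lambda}$, and we assume $2^{-1/\lambda}\le z_0$. As a function of $\rho$, $\theta$ satisfies
\[
\rho\theta'\le\lambda\theta,\qquad \rho|\theta'|+\rho^2|\theta''|\le C\lambda\rho^{\lambda/2}\sqrt\theta .
\]
By \eqref{eq:sizes} and $\mathcal P\psi=0$, for small $\lambda$ and $z\ge0$ we obtain
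\begin{equation}\label{eq:xi}
\xi_z\le0,\qquad |\mathcal P\xi|\le C\lambda\rho^{\lambda/2-4}\sqrt\theta .
\end{equation}

Put $f=\bar u-u$. Both $u_z$ and $\bar u_z$ are nonnegative on $[0,1]$, and $\arctan$ is concave on $[0,\infty)$. So
\[
e:=\arctan\bar u_z-\arctan u_z-f_z/\bar q\ge0 .
\]
Subtracting the two equations gives
\[
f_t=(f_z/\bar q+e)_z+(n-1)\Big(\frac{f}{\bar u^2}+\frac{f^2}{u\bar u^2}\Big).
\]
Multiply by $\xi$ and integrate by parts on $[0,1]$. There are no boundary terms, since $f_z=e=\xi_z=0$ at $z=0$ and $\xi$ vanishes near $z=1$. By \eqref{eq:sizes}, \eqref{eq:xi} and Young's inequality,
\begin{align*}
\frac{d}{dt}\int_0^1\xi f\,dz&=\int_0^1\Big(f\,\mathcal P\xi-\xi_ze+(n-1)\frac{\xi f^2}{u\bar u^2}\Big)dz\\
&\ge\int_0^1\Big(c\,\theta f^2\rho^{-5}-C\lambda\rho^{\lambda/2-4}\sqrt\theta\,|f|\Big)dz
\ge-C\lambda^2\int_{\{\rho\le1\}}\rho^{\lambda-3}\,dz .
\end{align*}
The region $\{\rho\le r,\ t>0\}$ has area $cr^3$, so $\iint_{\{\rho\le1\}}\rho^{\lambda-3}\,dz\,dt\le C/\lambda$.

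Suppose that $T_\delta>2^{-2/\lambda}$ along a sequence $\delta\to0$. Since $\xi\equiv0$ at time $2^{-2/\lambda}$, integration in time yields
\[
\int_0^1\xi f\,dz\,\Big|_{t=\delta^2}\le C\lambda .
\]
At $t=\delta^2$ we have $f\ge\Lambda z/\log^2z-C\delta$ on the support of $\xi$, and $\delta\int_0^1\xi\,dz\le C\delta^\lambda$. Let $\delta\to0$ and substitute $s=z^\lambda$. Fatou's lemma gives
\[
C\lambda\ge c\Lambda\int_0^1\frac{z^\lambda(1-2z^\lambda)_+^4}{z\log^2z}\,dz=c\Lambda\lambda\int_0^{1/2}\frac{(1-2s)^4}{\log^2s}\,ds .
\]
This is false once $\Lambda$ exceeds a dimensional constant. Hence $\limsup_{\delta\to0}T_\delta\le2^{-2/\lambda}$ for every small $\lambda$.
\end{proof}

By (W2), $F_t(K)$ stays a fixed positive distance from the region $\{|x|\ge u(z,t+\delta^2)\}$. As $\inf_tu(0,t)=0$, the set $F_t(K)$ misses the plane $\{z=0\}$ at some time before $T_\delta$. It then misses the plane at all later times. By Proposition \ref{prop:pinch}, it does so for every $t>0$.

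The two halves of $F(M)$ are therefore weak set flows, and
\[
F_t(M)=F_t(\partial K^+)\cup F_t(\partial K^-).
\]
The boundary of a convex body never fattens. Indeed, its dilates about an interior point have pairwise disjoint flows, and either all of these fatten or none does. So $M$ never fattens, which proves Theorem \ref{thm:sharp}(a).\qed

\medskip
The Hausdorff convergence to $F_1(\cC)$ also fails in this example. Apply Theorem \ref{thm:structure}(i) to $K^\pm$, and Corollary \ref{cor:strict} to the halves of $W$ inside the half-spaces $\{\pm z\ge0\}$. This shows that $t^{-1/2}F_t(M)$ stays away from $0\in\inte F_1(\cC)$.

\subsection{A minimal cone in $\R^8$}

We prove Theorem \ref{thm:sharp}(b). Write $x=(p,q)\in\R^2\times\R^6$ and set
\[
E=5|p|^2-|q|^2,\qquad W=\{E\le0\},\qquad \cC=\partial W .
\]
The cone $\cC$ is minimal but not area-minimizing \cite{Si,Lin}. By Ding \cite[Theorem 1.1]{Di}, a regular minimal cone that is not minimizing is the asymptotic cone of a smooth expander $\Gamma$ with nowhere vanishing mean curvature. Since $\cC$ is a static weak set flow, $\cC\subset F_{1-s}(\cC)$ for $0<s<1$. Hence $\sqrt s\,\Gamma\subset F_s(\cC)\subset F_1(\cC)$. These dilates sweep out an open set, because $x^\perp=2\mathbf H\ne0$ on $\Gamma$. So $\cC$ fattens.

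Obtain $K$ from $W\cap\overline{B_2}$ by rounding off its convex edge, keeping the profile in the $(|p|,|q|)$-plane convex. Then $K\subset W$ and $K\cap B_1=W\cap B_1$. Moreover $M\setminus\{0\}$ is smooth, connected and weakly mean convex, with positive mean curvature somewhere. We claim that
\begin{equation}\label{eq:inside}
F_t(K)\subset\inte K\qquad\text{for all }t>0 .
\end{equation}
Granting this, $F_h(M)\cap M=\emptyset$ for all $h>0$, and so $F_{t+h}(M)\cap F_t(M)=\emptyset$. An interior point of $F_t(M)$ would lie in $F_{t+h}(M)$ for small $h$. Hence $M$ never fattens. We prove \eqref{eq:inside} in three steps.

\emph{Step 1: $F_t(K)\subset W$.} We use a subcalibration of the kind found in \cite{DPP,Liu}. For $\varphi=|p|^2E$, direct computation gives
\[
|D\varphi|^2\,\tr_{D\varphi^\perp}D^2\varphi=8|p|^2E^2\big(11|p|^2+E\big).
\]
This is positive on $W^c=\{\varphi>0\}$. By \eqref{eq:touch}, $F(K)$ cannot touch $\varphi-\eps$ for any $\eps>0$.

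\emph{Step 2: $F_t(K)\subset\inte K\cup\{0\}$ for $t>0$.} By Step 1 and (W2), for small $t$ the set $F_t(K)\setminus K$ lies near the smooth part $M\setminus B_{1/2}$. There $d=\dist(\cdot,K)$ satisfies $\Delta d\ge-Cd$. By \eqref{eq:touch}, $F(K)$ cannot touch $d-\eps e^{2Ct}$ at such times. So $F_t(K)\subset K$ for small $t$, and by (W1) the sets $F_t(K)$ decrease for all $t$.

Suppose $F_t(K)$ met $M\setminus\{0\}$ at a positive time. Apply the strong maximum principle for viscosity subsolutions \cite{DL} in local graphical coordinates. It shows that $F_t(K)$ contains the whole connected set $M\setminus\{0\}$. This contradicts \eqref{eq:touch} at a point of positive mean curvature.

\emph{Step 3: the vertex.} Fix $t_1>0$ and $0<h<\frac14$, and put $Z(t)=F_{t_1+t}(K)$. Let $d$ now be the signed distance to $\cC$, negative in $\inte W$. In the region $\{0\le t<h,\ \sqrt{h-t}\le|x|\le\frac12\}$, consider
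\[
v=-\eps\Big(|x|-\frac{h-t}{|x|}\Big)\le0 .
\]
By Step 2, for small $\eps$ we have $d<v$ on $Z$ along the parabolic boundary. Throughout the region, $|v|/|x|+|Dv|+|x||D^2v|\le C\eps$.

For any hyperplane $P\subset\R^8$ we have $\tr_PD^2|x|\ge6/|x|$ and $\tr_PD^2(-1/|x|)\ge0$. Therefore
\[
v_t-\tr_PD^2v-|A|^2v\ge5\eps/|x| .
\]
At a touching point, Lemma \ref{lem:lin} for the static flow $\cC\setminus\{0\}$ bounds the left side by $C\eps^2/|x|$. So for small $\eps$ there is no touching point, and $d<v$ on $Z$ throughout the region.

Since $Z(h)\subset Z(t)$, letting $t\to h$ gives $d\le-\eps|x|$ on $Z(h)\cap B_{1/2}$. Now apply Proposition \ref{prop:avoid} with $V=Z(h)$ and $X=K$. For small $t>0$, it shows that near $0$ the set $Z(h+t)$ lies in $\inte F_t(K)\subset\inte W$. Thus $0\notin F_{t_1+h+t}(K)$. The numbers $t_1,h,t$ can be arbitrarily small, so \eqref{eq:inside} follows.\qed

\appendix
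\section{A degenerate expander}\label{app}

\begin{lemma}\label{lem:ode}
Let $n\ge2$. There are $m>0$ and smooth, even, positive functions $U,\zeta$ on $\R$ such that, with $q=1+U'^2$,
\begin{gather}
U''/q=(n-1)/U+\tfrac12(U-zU'),\label{eq:U}\\
(\zeta'/q)'-\tfrac12z\zeta'+\big((n-1)/U^2-1\big)\zeta=0 .\label{eq:zeta}
\end{gather}
For $z\ge0$ they satisfy
\[
0\le U'\le C,\qquad |U-mz|+|U''|\le C\jb z^{-1},\qquad \zeta\asymp\jb z^{-2},\qquad -\zeta'/\zeta\asymp z\jb z^{-2}.
\]
\end{lemma}

\begin{proof}
For $a>0$, solve \eqref{eq:U} with $U(0)=a$ and $U'(0)=0$. By \cite{AIC} and \cite[Section 2]{He}, the solution is global and even, $U'>0$ for $z>0$, and $U'\to m\in(0,\infty)$ as $z\to\infty$. The function $g=U-zU'$ satisfies
\[
g'+\tfrac12zq\,g=-(n-1)zq/U=O(1),
\]
so $g=O(1/z)$. By \eqref{eq:U}, $U''=O(1/z)$. Since $(U/z)'=-g/z^2$, we also get $U=mz+O(1/z)$ and $U'=m+O(z^{-2})$.

It remains to choose $a$. Put $b=(n-1)/U^2-1$, which exceeds $-1$ and is strictly decreasing on $[0,\infty)$. The function $\zeta=\exp(-\int_0^zqh)$ solves \eqref{eq:zeta} when
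\begin{equation}\label{eq:h}
h'=q\big(h+\tfrac z2\big)h+b,\qquad h(0)=0 .
\end{equation}
Let $\mathcal A$ be the set of $a$ for which $h<0$ at some $z>0$, and $\mathcal B$ the set for which $h>1$ at some $z>0$. Both sets are open.

Regard \eqref{eq:h} as a linear equation with source $b$. If $h(z_1)\le0$ for some $z_1>0$, then $b(z_1)<0$, and $h<0$ beyond $z_1$. If $h$ exceeds $1$, it increases from then on. So $\mathcal A$ and $\mathcal B$ are disjoint.

Every $a\ge\sqrt{n-1}$ lies in $\mathcal A$. For $a\le1$, rescaling \eqref{eq:U} shows that $U\le2a$ on $[0,ca]$, with $c$ independent of $a$. For small $a$ we then have $h'\ge\frac1{4a^2}-1$ on this interval, as long as $h$ exists, and so $a\in\mathcal B$. By connectedness, some $a>0$ lies in neither set.

For this $a$ we have $0<h\le1$ on $(0,\infty)$ and $h'(0)=b(0)>0$. Integrating \eqref{eq:h} from infinity gives
\[
h(z)=\int_z^\infty\exp\Big(-\frac12\int_z^s\sigma q(\sigma)\,d\sigma\Big)\,(-b-qh^2)(s)\,ds .
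\]
This first shows $h=O(1/z)$. Then $-b-qh^2=1+O(z^{-2})$ and $q=1+m^2+O(z^{-2})$, so the same formula gives $qh=2/z+O(z^{-3})$. The estimates for $\zeta$ follow.
\end{proof}

\begin{thebibliography}{CCMS}

\bibitem[AIC]{AIC} S.~Angenent, T.~Ilmanen and D.~L. Chopp, A computed example of nonuniqueness of mean curvature flow in $\R^3$, \emph{Comm. Partial Differential Equations} 20 (1995).

\bibitem[Ch]{Ch} J.~Chen, Genus increase in closed mean curvature flows, arXiv:2610.35000.

\bibitem[CGG]{CGG} Y.~G. Chen, Y.~Giga and S.~Goto, Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations, \emph{J. Differential Geom.} 33 (1991).

\bibitem[CCMS]{CCMS} O.~Chodosh, K.~Choi, C.~Mantoulidis and F.~Schulze, Mean curvature flow with generic initial data, \emph{Invent. Math.} 237 (2024).

\bibitem[CDHS]{CDHS} O.~Chodosh, J.~M. Daniels-Holgate and F.~Schulze, Mean curvature flow from conical singularities, \emph{Invent. Math.} 238 (2024); arXiv:2312.00759.

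\bibitem[CS]{CS} O.~Chodosh and F.~Schulze, Uniqueness of asymptotically conical tangent flows, \emph{Duke Math. J.} 170 (2021).

\bibitem[CIL]{CIL} M.~G. Crandall, H.~Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem[DL]{DL} F.~Da Lio, Remarks on the strong maximum principle for viscosity solutions to fully nonlinear parabolic equations, \emph{Commun. Pure Appl. Anal.} 3 (2004).

\bibitem[DPP]{DPP} G.~De Philippis and E.~Paolini, A short proof of the minimality of Simons cone, \emph{Rend. Semin. Mat. Univ. Padova} 121 (2009).

\bibitem[DS]{DS} A.~Deruelle and F.~Schulze, Generic uniqueness of expanders with vanishing relative entropy, \emph{Math. Ann.} 377 (2020).

\bibitem[Di]{Di} Q.~Ding, Minimal cones and self-expanding solutions for mean curvature flows, \emph{Math. Ann.} 376 (2020).

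\bibitem[ES]{ES} L.~C. Evans and J.~Spruck, Motion of level sets by mean curvature I, \emph{J. Differential Geom.} 33 (1991).

\bibitem[Gi]{Gi} Y.~Giga, \emph{Surface Evolution Equations: A Level Set Approach}, Birkh\"auser, 2006.

\bibitem[He]{He} S.~Helmensdorfer, A model for the behavior of fluid droplets based on mean curvature flow, \emph{SIAM J. Math. Anal.} 44 (2012).

\bibitem[HW1]{HW1} O.~Hershkovits and B.~White, Nonfattening of mean curvature flow at singularities of mean convex type, \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem[HW2]{HW2} O.~Hershkovits and B.~White, Avoidance for set-theoretic solutions of mean-curvature-type flows, arXiv:1809.03026.

\bibitem[HMW]{HMW} D.~Hoffman, F.~Mart\'in and B.~White, Expanders for mean curvature flow and counterexamples to Ilmanen's genus-reduction conjecture, arXiv:2605.09657.

\bibitem[I1]{I1} T.~Ilmanen, Elliptic regularization and partial regularity for motion by mean curvature, \emph{Mem. Amer. Math. Soc.} 108 (1994), no.~520.

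\bibitem[I2]{I2} T.~Ilmanen, Lectures on mean curvature flow and related equations (Trieste, 1995), arXiv:2601.21952.

\bibitem[I3]{I3} T.~Ilmanen, A strong maximum principle for singular minimal hypersurfaces, \emph{Calc. Var. Partial Differential Equations} 4 (1996).

\bibitem[INS]{INS} T.~Ilmanen, A.~Neves and F.~Schulze, On short time existence for the planar network flow, \emph{J. Differential Geom.} 111 (2019).

\bibitem[Lin]{Lin} F.-H. Lin, Minimality and stability of minimal hypersurfaces, \emph{Bull. Austral. Math. Soc.} 36 (1987).

\bibitem[Liu]{Liu} Z.~Liu, Stability inequalities for Lawson cones, \emph{Ann. Global Anal. Geom.} 56 (2019).

\bibitem[MP]{MP} E.~Mitidieri and S.~I. Pohozaev, A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities, \emph{Proc. Steklov Inst. Math.} 234 (2001).

\bibitem[SS]{SS} R.~Schoen and L.~Simon, Regularity of stable minimal hypersurfaces, \emph{Comm. Pure Appl. Math.} 34 (1981).

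\bibitem[Si]{Si} P.~Simoes, On a class of minimal cones in $\R^n$, \emph{Bull. Amer. Math. Soc.} 80 (1974).

\bibitem[Wh]{Wh} B.~White, A local regularity theorem for mean curvature flow, \emph{Ann. of Math.} 161 (2005).

\end{thebibliography}
\end{document}
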